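\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\epsilon}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\B}{\overline B}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}

\begin{document}

\title[Oscillation bounds and homogenization]
{Oscillation bounds for forced mean curvature flows
and application to homogenization in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain oscillation bounds for the mean curvature flow with a positive
forcing term $c$, under a condition on the ratio $\sup c/\inf c$ alone.
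We deduce that the flow homogenizes in every dimension, in periodic media and
in random media with a finite range of dependence, as soon as this ratio is at
most $\sqrt2$. No relation between $c$ and its gradient or its period is
needed. The constant $\sqrt2$ is the best one which does not depend on the
dimension. For laminar periodic media in dimension $n\ge7$, we find the exact
critical ratio.
\end{abstract}

\maketitle

\section{Introduction}

This work is about the limit as $\e\to0$ of the solution of the level set equation
\begin{equation}\label{eps}
\left\{\begin{array}{ll}
u^\e_t-\e\tr(P(Du^\e)D^2u^\e)+c(x/\e)|Du^\e|=0, & (x,t)\in\R^n\times(0,+\infty),\\[1mm]
u^\e(x,0)=u_0(x), & x\in\R^n,
\end{array}\right.
\end{equation}
where $n\ge2$, $P(q)=I-q\otimes q/|q|^2$ and $u_0$ is bounded and uniformly
continuous. The sublevel sets of $u^\e$ move with outward normal velocity
$c(x/\e)-\e\kappa$, where $\kappa$ is the sum of the principal curvatures.
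The forcing term $c$ is Lipschitz continuous and lies between two positive
constants. After a change of the units of length and time, we may assume
\begin{equation}\label{hyp}
1\le c(x)\le\gamma,\qquad |c(x)-c(y)|\le\Lambda|x-y|,\qquad x,y\in\R^n,
\end{equation}
with $\Lambda\ge1$. We call $\gamma$ the {\em contrast}. We say that
{\em homogenization holds} if there is a continuous, positively
$1$-homogeneous function $\overline H$ such that, for every $u_0$, the
functions $u^\e$ converge locally uniformly to the solution of
\begin{equation}\label{eff}
u_t+\overline H(Du)=0\ \text{ in }\R^n\times(0,+\infty),\qquad u(\cdot,0)=u_0.
\end{equation}

We prove that homogenization holds whenever $\gamma<\beta_n$, both for
periodic $c$ and, almost surely, for stationary random $c$ with a finite range
of dependence (Theorems~\ref{thm:per} and~\ref{thm:random}). The number
$\beta_n$ is defined by an ordinary differential equation and satisfies
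\begin{equation}\label{beta}
\beta_n\ge\sqrt{1+\Big(\frac n{n-1}\Big)^2},\qquad \lim_{n\to\infty}\beta_n=\sqrt2 .
\end{equation}
The simplest consequence is that, in these media,
\begin{equation}\label{root2}
\sup c\le\sqrt2\,\inf c\quad\Longrightarrow\quad
\text{homogenization holds in every dimension.}
\end{equation}
We also prove that~\eqref{root2} is false with any larger constant
(Theorem~\ref{thm:sharp}). In $\R^3$, a contrast of $1.8$ is allowed. For
periodic {\em laminar} media, i.e., when $c$ does not depend on $x_n$, the
exact threshold is $\beta_{n-1}$ if $n\ge7$.
\smallskip

The difficulty is best seen from the known results. Lions and
Souganidis~\cite{ls05} proved periodic homogenization under the condition
\begin{equation}\label{LS}
\inf\big(c^2-(n-1)|Dc|\big)>0,
\end{equation}
which yields gradient bounds independent of $\e$. Armstrong and
Cardaliaguet~\cite{ac18} treated random media under the same condition.
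Without~\eqref{LS}, such gradient bounds are not available. For $n=2$,
Caffarelli and Monneau~\cite{cm14} showed that $c>0$ is nevertheless enough in
periodic media, and Feldman~\cite{f19} obtained the effective speed of flat
fronts in random media. Their argument uses the topology of the plane, and the
conclusion fails for $n\ge3$: in the counterexample of~\cite{cm14}, thin
fingers run along fast tubes and leave the rest of the front behind.

Some restriction is therefore needed when $n\ge3$. Those we know of bound the
derivatives of $c$, or its size in terms of the period. They exclude, for
instance, a general composite of two phases $c=1$ and $c=1.01$ with a large
period and thin transition layers. As far as we know, it was open whether a
restriction on the values of $c$ alone can be sufficient.
\smallskip

Our starting point is an idea of Ley and Nguyen~\cite{ln14} for viscous
Hamilton--Jacobi equations. They bound the oscillation of a solution $\phi$
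before, and independently of, its gradient, by maximizing expressions like
$\phi(x)-L\phi(y)-\Psi(|x-y|)$ with a weight $L>1$. The weight makes the
gradient larger at one point than at the other, and no modulus of continuity
of the Hamiltonian in $x$ is used. They then make an exponential change of
function.

We use these two operations as well. Our equation is homogeneous of degree
one, and we do not get a pointwise contradiction from the doubling of
variables. We get a Poincar\'e inequality instead: for $\gamma'<\beta_n$,
\begin{equation}\label{J}
\gamma'\int\zeta\,dx\le J(\zeta):=\int\sqrt{\zeta^2+|D\zeta|^2}\,dx
\end{equation}
for all $\zeta\ge0$ supported in the region where the front is far ahead of
its neighborhood. The exponential change then produces functions $\zeta$ which
almost satisfy the reverse inequality, with $\gamma$ in place of $\gamma'$.
If $\gamma<\gamma'$, the two inequalities bound the length of the fingers.
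\smallskip

We add a few words on related works and on the tools that we borrow.
Pulsating waves for small smooth forcing terms were built by Dirr, Karali and
Yip~\cite{dky08}. We refer to~\cite{cls09} for sign-changing forcing terms, to
Gao and Kim~\cite{gk20} for the speeds of the head and of the tail of a front,
and to Jang~\cite{j24} for rates under~\eqref{LS}. The recent works of Fischer
and Ingmanns~\cite{fi26a,fi26b} concern a different regime, in which random
obstacles are present. Cesaroni and Novaga~\cite{cn13} used the functional $J$
to construct traveling waves in laminar media, in the spirit of
Muratov~\cite{m04}; we show that it controls non-laminar fronts too.
Inequality~\eqref{J} is a relative of the Heintze--Karcher inequality,
see~\cite{r87}. Concave test functions go back to Ishii and Lions~\cite{il90},
and superquadratic inf-convolutions are used as in Julin and
Juutinen~\cite{jj12}. Once the oscillation bound is known, the random case
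follows the scheme of~\cite{ac18}, with Feldman's observation~\cite{f19} that
a large scale Lipschitz bound is sufficient. Our counterexample is a
quantitative version of the one in~\cite{cm14}.
\smallskip

Section~\ref{sec:osc} contains the general oscillation bound and its
consequences for the flow. Section~\ref{sec:hom} deals with homogenization,
first in periodic and then in random media, and ends with the optimality of
the constants. Four auxiliary lemmas are proved in the appendix.

\section{Oscillation bounds for geometric equations}\label{sec:osc}

Under~\eqref{hyp}, we consider the unscaled equation
\begin{equation}\label{flow}
u_t-\tr(P(Du)D^2u)+c(x)|Du|=0\quad\text{in }\R^n\times(0,+\infty).
\end{equation}
Equations and inequalities are understood in the viscosity sense~\cite{cil92,g06}.
When the gradient of a test function vanishes, $P(0)$ stands for
$I-e\otimes e$ with a suitable unit vector $e$.

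The following facts are classical~\cite{ggis91,g06}. For each uniformly
continuous initial datum, \eqref{flow} has a unique solution which is
uniformly continuous on every strip $\R^n\times[0,T]$. Solutions are ordered
like their initial data. They are stable under locally uniform convergence of
$c$, within~\eqref{hyp}, and of equi-Lipschitz initial data. If $u$ is a
solution and $\Theta$ is nondecreasing and Lipschitz continuous, then
$\Theta(u)$ is a solution.

We write $u_p$ for the solution with initial datum $p\cdot x$. For $|e|=1$,
comparison gives $e\cdot x-\gamma h\le u_e(x,h)\le e\cdot x-h$, and then
\begin{equation}\label{time}
-\gamma h\le u_e(x,t+h)-u_e(x,t)\le-h,\qquad t,h\ge0 .
\end{equation}

\subsection{A general result for the oscillation}

We first define the critical constants. For $N\ge2$ and $\gamma>1$, consider
\begin{equation}\label{ode}
f'(r)+\frac{N-1}{r}f(r)+\sqrt{1-f(r)^2}=\gamma,\qquad f(0)=0.
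\end{equation}
Geometrically, $f/\sqrt{1-f^2}$ is the slope of a rotationally symmetric
finger in $\R^{N+1}$ which travels with speed $1$ under the constant forcing
$\gamma$.

\begin{lem}\label{lem:ode}
There is a unique $r_N(\gamma)\in(0,+\infty)$ such that~\eqref{ode} has a
solution $f\in C^1([0,r_N(\gamma)])$ with $f'>0$ and $f(r_N(\gamma))=1$.
The function $r_N$ is strictly decreasing. The numbers
\[
\beta_N:=\sup\{\gamma>1:\ r_N(\gamma)>N-1\}
\]
are finite and satisfy~\eqref{beta}.
\end{lem}

The proof is in the appendix. Thus $r_N(\gamma)>N-1$ for $\gamma<\beta_N$, and
$r_N(\gamma)<N-1$ for $\gamma>\beta_N$.

To cover laminar media, we fix $2\le N\le n$ and write
$x=(x',x'')\in\R^N\times\R^{n-N}$. The general case is $N=n$, where there is
no variable $x''$.

\begin{thm}\label{thm:osc}
Let $1\le\gamma<\beta_N$ and $K\ge1$. There exist $\eta\in(0,\frac15)$ and
$C>0$, depending only on $n,N,\gamma,K$, with the following property.
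Let $v(x)=v'(x')+p''\cdot x''$ be continuous, with $|p''|\le1$, and let $\ell$
be $(1+\eta)$-Lipschitz continuous on $\R^n$. Assume that $v-2|x|$ and
$\ell-v$ are bounded from above, and that, for some $\rho\ge1$,
\begin{align}
&-\tr(P(Dv)D^2v)+|Dv|\le K\quad\text{in }\R^n,\label{sub}\\
&-\tr(P(Dv)D^2v)+\gamma|Dv|\ge1\quad\text{in }\{v<\ell\},\label{super}\\
&\text{every closed ball of radius $\rho$ meets }\{v\ge\ell\}.\label{dense}
\end{align}
Then $v\ge\ell-C\rho$ in $\R^n$.
\end{thm}

We fix $\gamma'\in(\gamma,\beta_N)$, and then $\eta\in(0,\frac15)$ such that
\[
\theta:=\sqrt{2-(1+2\eta)^2}>\gamma/\gamma' .
\]
The theorem results from two opposite integral inequalities, which we prove
first. In both of them we integrate a pointwise inequality by means of the
next lemma, proved in the appendix. For $\tau>0$, set
\[
\mathcal M_\tau(q,X)=\frac1{\sqrt{\tau^2+|q|^2}}
\Big(\tr X-\frac{Xq\cdot q}{\tau^2+|q|^2}\Big).
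\]

\begin{lem}\label{lem:ibp}
Let $W$ be locally semiconvex in an open set, and let $D^2W$ be its Alexandrov
Hessian. If $\zeta\ge0$ is Lipschitz continuous with compact support in this
set, then
\[
\int\zeta\,\mathcal M_\tau(DW,D^2W)\le-\int\frac{DW\cdot D\zeta}{\sqrt{\tau^2+|DW|^2}} .
\]
The reverse inequality holds if $W$ is locally semiconcave.
\end{lem}

\begin{lem}\label{lem:doubling}
Under the assumptions of Theorem~\ref{thm:osc}, there is
$M_0=M_0(N,\gamma',K)>0$ such that~\eqref{J} holds for every Lipschitz
continuous $\zeta\ge0$ with compact support in $\{\ell-v>M_0\rho\}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:doubling}]
In Steps 1--3, the points $x,y$ belong to $\R^N$.

\step{1. The test function.}
Let $f$ solve~\eqref{ode} with $\gamma'$ in place of $\gamma$, and fix
$N-1<R_0<R_1<r_N(\gamma')$. Define $\Psi$ by $\Psi(0)=0$ and
\[
\Psi'(r)=\frac{f}{\sqrt{1-f^2}}(R_1-r),\qquad0\le r\le R_0 .
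\]
It is concave. We extend it to a concave function in $C^2([0,+\infty))$ with
$\Psi'\ge\sigma_0$ for some $\sigma_0>0$. Choose $L$ such that
\begin{equation}\label{L}
L\sigma_0\ge3,\qquad1-\frac K{L\sigma_0}>\frac{N-1}{R_0},
\end{equation}
and set
\[
W(y)=\max_{x\in\R^N}\Big\{\frac{v'(x)}L-\Psi(|x-y|)\Big\},\qquad
\mathcal O=\{y\in\R^N:\ LW(y)>v'(y)\}.
\]
The maximum is attained, $W$ is Lipschitz continuous and $\mathcal O$ is open.
When $y$ stays in a compact subset of $\mathcal O$, the maximizers $x$ stay
bounded and $|x-y|$ stays away from $0$, since $v'$ is continuous. Near each
point of $\mathcal O$, the function $W$ is therefore a supremum of functions
bounded in $C^2$. Hence it is locally semiconvex in $\mathcal O$.

\step{2. Viscosity inequality.}
Let $y\in\mathcal O$ be a point where $W$ is twice differentiable, and let $x$
be a maximizer. Put
\[
r=|x-y|>0,\qquad\omega=\frac{x-y}r,\qquad\Pi=I-\omega\otimes\omega,\qquad\sigma=\Psi'(r).
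\]
The function $v'(x)/L-\Psi(|x-\cdot|)$ touches $W$ from below at $y$, so
\begin{equation}\label{normal}
DW(y)=\sigma\omega,\qquad D^2W(y)\omega\cdot\omega\ge-\Psi''(r).
\end{equation}
For $\lambda\in[0,1]$ and $h\in\R^N$, we have
\[
v'(x+h)/L\le W(y+\lambda\Pi h)+\Psi(|x-y+h-\lambda\Pi h|),
\]
with equality at $h=0$. It follows that $(L\sigma\omega,LX)\in J^{2,+}v'(x)$, where
\[
X=\lambda^2\,\Pi D^2W(y)\Pi+(1-\lambda)^2\frac\sigma r\,\Pi+\Psi''(r)\,\omega\otimes\omega .
\]
We insert this jet in~\eqref{sub}. The full gradient is
$q=(L\sigma\omega,p'')$. The last term of $X$ contributes
$L\Psi''(r)|p''|^2/|q|^2\le0$ to the trace, and $|q|\ge L\sigma$.
Using~\eqref{L}, we obtain
\[
\lambda^2\tr(\Pi D^2W(y))+(1-\lambda)^2\frac{(N-1)\sigma}r
\ \ge\ \sigma-\frac KL\ >\ \frac{(N-1)\sigma}{R_0}.
\]
The choice $\lambda=0$ shows that $r<R_0$. The choice $\lambda=1-r/R_0$ then gives
\begin{equation}\label{tangent}
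\tr(\Pi D^2W(y))\ge\frac{(N-1)\sigma}{R_0-r}\ge\frac{(N-1)\sigma}{R_1-r}.
\end{equation}

\step{3. Mean curvature of the graph of $W$.}
Let $Q=\sqrt{1+\sigma^2}$. With $f$ and $f'$ evaluated at $R_1-r$, we have
$\sigma/Q=f$, $1/Q=\sqrt{1-f^2}$ and $-\Psi''(r)=Q^3f'$. By~\eqref{normal},
\eqref{tangent} and~\eqref{ode},
\[
\mathcal M_1(DW,D^2W)=\frac{\tr(\Pi D^2W)}Q+\frac{D^2W\omega\cdot\omega}{Q^3}
\ge\frac{(N-1)f}{R_1-r}+f'=\gamma'-\frac1{\sqrt{1+|DW|^2}} .
\]
This holds almost everywhere in $\mathcal O$.

\step{4. Conclusion.}
We regard $W$ as a function on $\R^n$. If $\zeta\ge0$ has compact support in
$\mathcal O\times\R^{n-N}$, then Lemma~\ref{lem:ibp} and the Cauchy--Schwarz
inequality give
\[
\gamma'\int\zeta\le\int\frac{\zeta-DW\cdot D\zeta}{\sqrt{1+|DW|^2}}\le J(\zeta).
\]
Now let $y\in\R^n$. By~\eqref{dense}, there is $x\in\B(y,\rho)$ with
$v(x)\ge\ell(x)\ge\ell(y)-2\rho$. Thus $v(x',y'')\ge\ell(y)-3\rho$ and
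\[
LW(y')-v'(y')\ge v(x',y'')-v(y)-L\Psi(\rho)\ge\ell(y)-v(y)-(3+L\Psi'(0))\rho .
\]
The lemma follows with $M_0=3+L\Psi'(0)$.
\end{proof}

For $0<\e\le\frac18$, we introduce the inf-convolution
\[
v_\e(y)=\min_{z\in\R^n}\Big\{v(z)+\frac{|y-z|^4}{4\e}\Big\}.
\]
It is locally semiconcave, and it increases to $v$ locally uniformly as
$\e\downarrow0$. Since $\ell$ is $2$-Lipschitz continuous and
$2r-r^4/(4\e)\le1$ for $r\ge0$, a minimizer $z$ satisfies
\begin{equation}\label{foot}
\ell(z)-v(z)\ge\ell(y)-v_\e(y)-1 .
\end{equation}

\begin{lem}\label{lem:exp}
Under the assumptions of Theorem~\ref{thm:osc}, let $\tilde\ell\le\ell-1$ be
$(1+2\eta)$-Lipschitz continuous and let $g=\exp(\tilde\ell-v_\e)$. If $k\ge1$
and $\zeta=(g-k)^+$ has compact support, then
\[
\theta J(\zeta)\le\gamma\int\zeta+3k\,|\{g>k\}| .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Write $q=Dv_\e$, $X=D^2v_\e$ and $p=D\tilde\ell$.

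\step{1. Pointwise inequality.}
Let $y\in\{g>k\}$ be a point where $v_\e$ is twice differentiable, and let $z$
be a minimizer. Then $(q,X)\in J^{2,-}v(z)$, and $z\in\{v<\ell\}$
by~\eqref{foot}. So~\eqref{super} gives
\[
\tr X-Xe\cdot e\le\gamma|q|-1,
\]
where $e=q/|q|$ if $q\ne0$, and $e$ is some unit vector otherwise. Moreover,
$v(z)+|\cdot-z|^4/(4\e)$ touches $v_\e$ from above at $y$. Hence
$|q|=|y-z|^3/\e$ and $X\le3\e^{-1/3}|q|^{2/3}I$. With
$Q=\sqrt{\tau^2+|q|^2}$, we have $\tau^2|q|^{2/3}\le\tau^{2/3}Q^2$, and therefore
\[
\mathcal M_\tau(q,X)=\frac1Q\Big(\tr X-Xe\cdot e+\frac{\tau^2}{Q^2}Xe\cdot e\Big)
\le\gamma-\frac{1-3\e^{-1/3}\tau^{2/3}}Q .
\]

\step{2. Integration.}
We have $D\zeta=g(p-q)$ almost everywhere in $\{g>k\}$. We apply
Lemma~\ref{lem:ibp} to $v_\e$ and let $\tau\to0$. By monotone convergence,
$\zeta/|q|$ is integrable on $\{g>k\}$, so $q\neq0$ almost everywhere in this
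set. We obtain
\begin{equation}\label{integ}
\int_{\{g>k\}}\Big[(\zeta+k)\frac{q\cdot(q-p)}{|q|}+\frac\zeta{|q|}\Big]\le\gamma\int\zeta .
\end{equation}

\step{3. Lower bound for the integrand.}
Let $s=|q-p|$. Since $2-|p|^2\ge\theta^2$ and $\theta\le1$,
\[
\frac{q\cdot(q-p)+1}{|q|}=\frac{|q|^2+s^2+2-|p|^2}{2|q|}
\ge\sqrt{s^2+\theta^2}\ge\theta\sqrt{1+s^2}.
\]
We also have $q\cdot(q-p)/|q|\ge s-2|p|\ge s-3$. The integrand
in~\eqref{integ} is thus at least
\[
\theta\zeta\sqrt{1+s^2}+ks-3k\ \ge\ \theta\sqrt{\zeta^2+(\zeta+k)^2s^2}-3k
\ =\ \theta\sqrt{\zeta^2+|D\zeta|^2}-3k .\qedhere
\]
\end{proof}

We can now combine the two lemmas by a truncation argument of De Giorgi type.

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
Set $M=M_0\rho$ and $D=\sup(\ell-v)-M$. It is enough to bound $D$, and we may
assume $D>2$.

\step{1. Localization.}
Choose $y_0$ with $(\ell-v)(y_0)\ge M+D-1$, and set
\[
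\tilde\ell(y)=\ell(y)-M-1-\eta|y-y_0|,\qquad g=\exp(\tilde\ell-v_\e).
\]
By~\eqref{foot}, $\log g(y)\le D-\eta|y-y_0|$, so
$\{g\ge1\}\subset\B(y_0,D/\eta)$. We fix $\e$ so small that $v-v_\e<1$ on this
ball. Then $\{g\ge1\}\subset\{\ell-v>M\}$. Moreover
$\bar k:=\max g\ge e^{D-2}>1$.

\step{2. Estimates on the level sets.}
For $k\ge1$, let $\zeta=(g-k)^+$, $I(k)=\int\zeta$ and $A(k)=|\{g>k\}|$.
Lemmas~\ref{lem:doubling} and~\ref{lem:exp} both apply to $\zeta$. They give
\[
I(k)\le J(\zeta)\le C_1kA(k),\qquad C_1=\frac3{\theta-\gamma/\gamma'} .
\]
By the H\"older and Sobolev inequalities,
$I(k)\le A(k)^{1/n}\int|D\zeta|\le C_1kA(k)^{1+1/n}$.

\step{3. End of the proof.}
The function $I$ is Lipschitz continuous, $I'=-A$ almost everywhere, and $I>0$
on $[1,\bar k)$. On this interval, the last inequality reads
\[
-\frac d{dk}I^{1/(n+1)}\ge C_1^{-n/(n+1)}\frac d{dk}k^{1/(n+1)} .
\]
We integrate it and use $I(1)\le C_1A(1)$. This yields
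$\bar k^{1/(n+1)}\le1+C_1A(1)^{1/(n+1)}$. By Step 1, we get
$e^{D-2}\le C(1+D^n)$ with $C=C(n,\eta,C_1)$. Hence $D$ is bounded.
\end{proof}

\subsection{Oscillation bounds in periodic media}

\begin{thm}\label{thm:flat}
Assume~\eqref{hyp}. Suppose that $c$ depends only on $x'\in\R^N$, where
$2\le N\le n$, that it is $a\Z^N$-periodic for some $a>0$, and that
$\gamma<\beta_N$. For every unit vector $e$, there is $\bar c(e)\in[1,\gamma]$ such that
\[
|u_e(x,t)-e\cdot x+\bar c(e)t|\le C(1+a),\qquad x\in\R^n,\ t\ge0,
\]
where $C$ depends only on $n,N,\gamma$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By uniqueness, $w=u_e-e\cdot x$ depends only on $(x',t)$ and is periodic in
$x'$. Let $\overline w(t)$ and $\underline w(t)$ be the maximum and the
minimum of $w(\cdot,t)$.

Fix $t>0$ and let $v=u_e(\cdot,t)$. If $v-\varphi$ has a strict local maximum
at $x_0$, then $u_e(x,s)-\varphi(x)-j(s-t)^2$ has local maximum points which
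converge to $(x_0,t)$ as $j\to\infty$. At these points, the time derivative of
the test function lies in $[-\gamma,-1]$ by~\eqref{time}. We argue similarly
at minima, and find
\[
1\le-\tr(P(Dv)D^2v)+c(x)|Dv|\le\gamma\quad\text{in }\R^n .
\]
Theorem~\ref{thm:osc} applies with $K=\gamma$,
$\ell(x)=e\cdot x+\overline w(t)$ and $\rho=1+a\sqrt n$. It gives
$\overline w(t)-\underline w(t)\le C(1+a)$.

By comparison, $\overline w$ is subadditive and $\underline w$ is
superadditive. So $\overline w(t)/t$ and $\underline w(t)/t$ have a common
limit $-\bar c(e)$, and $\underline w(t)\le-\bar c(e)t\le\overline w(t)$ for all $t$.
\end{proof}

\subsection{Large scale Lipschitz bounds in arbitrary media}

Here $c$ only satisfies~\eqref{hyp}. For a nonempty compact set $S$, let $S_t$
be the zero set at time $t$ of the solution of~\eqref{flow} with initial datum
$\dist(\cdot,S)$. Recall from~\cite{g06} that $S_t=\{u(\cdot,t)\le0\}$ for any
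solution $u$ with $\{u(\cdot,0)\le0\}=S$ and
$\liminf_{|x|\to\infty}u(x,0)>0$. The evolution preserves inclusions, and
$(S_t)_s=S_{t+s}$. Comparison with spheres gives, for $r>n-1$,
\begin{equation}\label{balls}
\B\Big(x,r+\Big(1-\frac{n-1}r\Big)t\Big)\subset\B(x,r)_t,\qquad
S_1\subset S+\B(0,\gamma+n+1).
\end{equation}

We say that $S$ is {\em admissible} if it is nonempty, compact, and a union of
closed balls of radius $2(n-1)$. In this case $S+\B(0,t/2)\subset S_t$, the
sets $S_t$ increase, and the {\em arrival time}
\[
m(x,S)=\min\{t\ge0:\ x\in S_t\}
\]
satisfies $m(x,S)\le2\dist(x,S)$. The next lemma is proved in the appendix.

\begin{lem}\label{lem:arrival}
Let $S$ be admissible.
\begin{itemize}
\item[(i)] The function $m=m(\cdot,S)$ is continuous. It is a subsolution in
$\R^n$, and a supersolution in $\R^n\setminus S$, of
$-\tr(P(Dm)D^2m)+c(x)|Dm|=1$.
\item[(ii)] If $\tilde c$ satisfies~\eqref{hyp} and equals $c$ in a
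neighborhood of $S_t\setminus\operatorname{int}S$, then $c$ and $\tilde c$
give the same sets $S_s$ for $s\le t$.
\end{itemize}
\end{lem}

\begin{thm}\label{thm:lip}
Assume~\eqref{hyp} with $\gamma<\beta_n$. There is $C=C(n,\gamma)$ such that,
for every admissible set $S$,
\[
|m(x,S)-m(y,S)|\le2|x-y|+C,\qquad x,y\in\R^n .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Let $\eta$ be given by Theorem~\ref{thm:osc} for $N=n$ and $K=1$. Define
$\rho$ by $1-(n-1)/\rho=1/(1+\eta)$, and set $m=m(\cdot,S)$ and
$\overline m(y)=\max_{\B(y,\rho)}m$. Since $\B(y,\rho)\subset S_{\overline m(y)}$,
the first inclusion in~\eqref{balls} shows that $\overline m$ is
$(1+\eta)$-Lipschitz continuous.

For $T>0$, let $\ell=\min\{\overline m,T\}-2\rho$. Then $\ell-m\le T$. On $S$
we have $\overline m\le2\rho$, so $\{m<\ell\}$ does not meet $S$.
By Lemma~\ref{lem:arrival}(i), $v=m$ satisfies~\eqref{sub} and~\eqref{super}.
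Each ball $\B(y,\rho)$ contains a point $x$ with
$m(x)=\overline m(y)\ge\overline m(x)-2\rho\ge\ell(x)$, which
is~\eqref{dense}. Theorem~\ref{thm:osc} gives $m\ge\ell-C\rho$. Letting
$T\to\infty$, we find $\overline m-(C+2)\rho\le m\le\overline m$, and the
result follows.
\end{proof}

\begin{cor}\label{cor:lip}
Assume~\eqref{hyp} with $\gamma<\beta_n$. There is $C_0=C_0(n,\gamma)$ such that
\begin{equation}\label{lsl}
|u_e(x,t)-u_e(y,t)|\le C_0(1+|x-y|),\qquad|e|=1,\ x,y\in\R^n,\ t\ge0 .
\end{equation}
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
For $r\in\R$, let $m_r(x)=\min\{t\ge0:u_e(x,t)\le r\}$. The initial data
$|x-(r-R)e|-R+r$ are at least $e\cdot x$, and converge to $e\cdot x$ as
$R\to\infty$. Comparison, stability and~\eqref{time} give
\begin{equation}\label{limit}
m_r(x)=\lim_{R\to\infty}m\big(x,\B((r-R)e,R)\big).
\end{equation}
Take $r=u_e(x,t)$. Then $m_r(x)=t$, so $m_r(y)\le t+2|x-y|+C$ by
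Theorem~\ref{thm:lip}. By~\eqref{time}, $u_e(y,t)\le r+\gamma(2|x-y|+C)$.
\end{proof}

\section{Homogenization}\label{sec:hom}

\subsection{From affine to general initial data}

In this subsection, we assume only~\eqref{hyp} and~\eqref{lsl}. The first
lemma limits the influence of distant initial values. It is a version for
level set functions of the localization estimates of~\cite{ac18,f19}, and is
proved in the appendix.

\begin{lem}\label{lem:window}
There is $C=C(n,\gamma,\Lambda,C_0)\ge2$ with the following property. Let $u$
solve~\eqref{flow}, and let $|p|\le1$, $x_0\in\R^n$ and $t,R\ge C$. For either
choice of sign, if $\pm(u(y,0)-p\cdot y)\le0$ for $y\in\B(x_0,Rt)$, then
\[
\pm(u-u_p)(x_0,t)\le C\Big(1+\frac t{\log R}\Big).
\]
\end{lem}

The reduction to affine data which follows is in the spirit of~\cite{dk17}.

\begin{lem}\label{lem:affine}
Assume~\eqref{hyp} and~\eqref{lsl}. Suppose that, for a dense set of unit
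vectors $e$,
\begin{equation}\label{aff}
\e\,u_e(x/\e,t/\e)\to e\cdot x-\bar c(e)t\quad\text{locally uniformly as }\e\to0 .
\end{equation}
Then $\bar c$ extends continuously to the unit sphere, \eqref{aff} holds for
all $e$, and homogenization holds with $\overline H(p)=\bar c(p/|p|)|p|$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:affine}]\

\step{1. Continuity of $\bar c$.}
If $R$ is large and $|e-e'|\le R^{-2}$, Lemma~\ref{lem:window} gives
\[
|u_e-u_{e'}|(x,t)\le\frac{|x|+Rt}{R^2}+C\Big(1+\frac t{\log R}\Big)
\]
for $t\ge C$. By~\eqref{time}, this holds for all $t\ge0$ with a larger
constant. After rescaling, we see that $\bar c$ is uniformly continuous and
that~\eqref{aff} extends to all $e$. Since $u_p=|p|u_{p/|p|}$, we obtain
$\e u_p(x/\e,t/\e)\to p\cdot x-\overline H(p)t$ locally uniformly, for all $p$.

\step{2. The half-relaxed limits.}
The functions $u^\e$ are uniformly bounded. Let $\overline u$ and
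$\underline u$ be their upper and lower half-relaxed limits. Suppose that
$\overline u-\varphi$ has a local maximum equal to $0$ at $(x_0,t_0)$, with
$t_0>0$. Put $p=D\varphi(x_0,t_0)$ and $\lambda=\varphi_t(x_0,t_0)$.
Dividing $u^\e$ and $\varphi$ by a constant, we may assume $|p|\le1$.

Fix $R$ large and $\delta>0$. If $h>0$ is small, then for all small $\e$,
\[
u^\e(y,t_0-h)\le\varphi(x_0,t_0)+p\cdot(y-x_0)-\lambda h+\delta h,\qquad|y-x_0|\le2Rh .
\]
Along a subsequence, take $(x_\e,t_\e)\to(x_0,t_0)$ with
$u^\e(x_\e,t_\e)\to\varphi(x_0,t_0)$. Put $h_\e=t_\e-t_0+h$. After rescaling,
Lemma~\ref{lem:window} gives
\[
u^\e(x_\e,t_\e)\le\varphi(x_0,t_0)-p\cdot x_0-\lambda h+\delta h
+\e\,u_p\Big(\frac{x_\e}\e,\frac{h_\e}\e\Big)+C\Big(\e+\frac{h_\e}{\log R}\Big).
\]
Letting $\e\to0$, we get $\lambda+\overline H(p)\le\delta+C/\log R$. So
$\overline u$ is a subsolution of the equation in~\eqref{eff}. In the same
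way, $\underline u$ is a supersolution.

\step{3. Conclusion.}
If $\psi$ has bounded first and second derivatives, then $\psi\pm C_\psi t$
are super- and subsolutions of the equation in~\eqref{eps} for all $\e\le1$.
Approximating $u_0$ uniformly by such functions, we find
$\overline u=\underline u=u_0$ at $t=0$. The comparison principle
for~\eqref{eff} ends the proof.
\end{proof}

\subsection{Periodic media}

\begin{thm}\label{thm:per}
Assume~\eqref{hyp} and let $c$ be $a\Z^n$-periodic for some $a>0$.
If $\gamma<\beta_n$, then homogenization holds. If $n\ge3$ and $c$ does not
depend on $x_n$, it is enough to assume $\gamma<\beta_{n-1}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Theorem~\ref{thm:flat}, with $N=n$ or $N=n-1$, gives both~\eqref{lsl}
and~\eqref{aff}. We conclude by Lemma~\ref{lem:affine}.
\end{proof}

\subsection{Random media}

Let $\Omega$ be the set of functions satisfying~\eqref{hyp}, with the topology
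of locally uniform convergence. For $U\subset\R^n$, let $\F(U)$ be the
$\sigma$-algebra generated by the values $c(x)$, $x\in U$. We consider a Borel
probability $\Prob$ on $\Omega$ such that, for some $d>0$,
\begin{equation}\label{frd}
\left\{\begin{array}{l}
\text{$\Prob$ is invariant under the translations of $\R^n$,}\\
\text{$\F(U)$ and $\F(V)$ are independent if $\dist(U,V)\ge d$.}
\end{array}\right.
\end{equation}
In this subsection, constants depend only on $n,\gamma,\Lambda,d$.

\begin{thm}\label{thm:random}
Assume~\eqref{frd} and $\gamma<\beta_n$. Then homogenization holds almost
surely, with a deterministic Hamiltonian $\overline H$. Moreover, for $|e|=1$,
$x\in\R^n$, $t\ge1$ and $\lambda\ge0$,
\begin{equation}\label{rate}
\Prob\big(|u_e(x,t)-e\cdot x+\overline H(e)t|>Ct^{2/3}+\lambda\big)\le Ce^{-\lambda^2/(Ct)} .
\end{equation}
\end{thm}

We first bound the fluctuations of arrival times by the martingale argument
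of~\cite{ac18,f19}, which Theorem~\ref{thm:lip} makes available here.

\begin{lem}\label{lem:fluct}
Under the assumptions of Theorem~\ref{thm:random}, for every admissible $S$,
$x\in\R^n$ and $\lambda\ge0$,
\[
\Prob\big(|m(x,S)-\E m(x,S)|>\lambda\big)\le2\exp\Big(-\frac{\lambda^2}{C(1+\dist(x,S))}\Big).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:fluct}]
Write $m=m(x,S)$. The quantities below are Borel functions of $c$, by
stability. A Borel function which depends only on the restriction of $c$ to a
closed set $U$ is $\F(U)$-measurable. Indeed, it is unchanged when $c$ is
replaced by $\min\{\gamma,\inf_{y\in U}(c(y)+\Lambda|\cdot-y|)\}$.

\step{1. The filtration.}
For an integer $k\ge0$, let $V_k$ be the union of the closed unit cubes of the
lattice $\Z^n$ which meet $S_k$. It is a neighborhood of $S_k$, and it takes
finitely many values by~\eqref{balls}. Let $\F_k$ be generated by $V_k$ and
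the restriction of $c$ to $V_k$. By Lemma~\ref{lem:arrival}(ii), the event
$\{V_k=V\}$ belongs to $\F(V)$, the $\F_k$ form a filtration, and
$\min\{m,k\}$ is $\F_k$-measurable.

For a possible value $V$, the set $V^+=V+\B(0,2n+d)$ is admissible. Put
$G(V)=\E\,m(x,V^+)$. By Lemma~\ref{lem:arrival}(ii), $m(x,V^+)$ depends only
on the restriction of $c$ to $\{\dist(\cdot,V)\ge d\}$. So it is independent
of $\F(V)$, and
\[
\E[m(x,V_k^+)\,|\,\F_k]=G(V_k).
\]

\step{2. The increments.}
Theorem~\ref{thm:lip} gives $S_k\subset V_k^+\subset S_{k+C}$. Hence
$|(m-k)^+-m(x,V_k^+)|\le C$, and the martingale $M_k=\E[m\,|\,\F_k]$ satisfies
\[
|M_k-\min\{m,k\}-G(V_k)|\le C .
\]
By~\eqref{balls}, consecutive values $V=V_k$ and $\tilde V=V_{k+1}$ satisfy
$V\subset\tilde V\subset V+\B(0,C)$. For every medium in $\Omega$, we then
have $V^+\subset\tilde V^+\subset(V^+)_{2C}$, since $V^+$ is admissible. So
$|G(V)-G(\tilde V)|\le2C$, and the increments of $M_k$ are bounded by a
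constant. So is $M_0-\E m$, because $V_0$ is deterministic. Finally, $M_k=m$
for $k\ge2\dist(x,S)$. We conclude by Azuma's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Fix a unit vector $e$. Set $w=u_e-e\cdot x$ and $\nu(t)=\E\,w(0,t)$. The law
of $w(x,t)$ does not depend on $x$.

\step{1. Fluctuations of $w$.}
Let $t\ge1$. By~\eqref{time}, for $r\le0$ the time $m_r(0)$ of~\eqref{limit}
is Lipschitz continuous in $r$ and lies in $[|r|/\gamma,|r|]$. So there is
$r\in[-\gamma t,-t]$ with $\E\,m_r(0)=t$. Again by~\eqref{time},
$|w(0,t)-r|\le\gamma|m_r(0)-t|$. Lemma~\ref{lem:fluct} and~\eqref{limit} give
a Gaussian tail at scale $\sqrt t$ for $w(0,t)-r$. After centering,
\begin{equation}\label{gauss}
\Prob(|w(x,t)-\nu(t)|>\lambda)\le Ce^{-\lambda^2/(Ct)} .
\end{equation}
Let $X(t,R)=\max_{|y|\le R}|w(y,t)-\nu(t)|$, for $R\ge2$. By~\eqref{lsl} and a
union bound over a unit grid,
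\begin{equation}\label{max}
\Prob(X(t,R)>C+\lambda)\le CR^ne^{-\lambda^2/(Ct)},\qquad
\E X(t,R)\le C\sqrt{t\log R}.
\end{equation}

\step{2. The mean is almost additive.}
We claim that
\begin{equation}\label{add}
|\nu(t+s)-\nu(t)-\nu(s)|\le Ct^{2/3},\qquad0\le s\le t,\ t\ge1 .
\end{equation}
For bounded $s$, this follows from~\eqref{time}. For large $s$, we apply
Lemma~\ref{lem:window}, with $R=\exp(t^{1/3})$, to the solutions
$u_e(\cdot,t+\cdot)-\nu(t)\mp X(t,Rs)$. It gives
\[
|w(0,t+s)-\nu(t)-w(0,s)|\le X(t,Rs)+C(1+st^{-1/3}).
\]
Taking expectations and using~\eqref{max}, we obtain~\eqref{add}.

By~\eqref{add} with $s=t$, the limit $\alpha(t)=\lim_k2^{-k}\nu(2^kt)$ exists
for all $t>0$, and $|\alpha(t)-\nu(t)|\le Ct^{2/3}$ for $t\ge1$. By~\eqref{add}
again, $\alpha$ is additive. As $-\gamma t\le\alpha(t)\le-t$, it is linear, say
$\alpha(t)=-\bar c(e)t$. With~\eqref{gauss}, this proves~\eqref{rate} for
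$\overline H(e)=\bar c(e)$.

\step{3. Almost sure convergence.}
By~\eqref{max} and the Borel--Cantelli lemma, almost surely
$X(k,k^2)\le k^{2/3}$ for all large integers $k$. Together with Step 2
and~\eqref{time}, this gives~\eqref{aff} almost surely, for each fixed $e$. We
apply Lemma~\ref{lem:affine} with a countable dense set of directions. The
continuous extension which it provides equals $\bar c(e)$ at every $e$,
since~\eqref{aff} holds almost surely with both values.
\end{proof}

\subsection{Optimality of the constants and comments}

\begin{thm}\label{thm:sharp}
Let $n\ge7$ and $\gamma>\beta_{n-1}$. There is a smooth periodic function $c$,
independent of $x_n$ and with $1\le c\le\gamma$, such that, for
$u_0(x)=\arctan x_n$, the solutions of~\eqref{eps} do not converge locally
uniformly along any sequence $\e\to0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $N=n-1$, $R=N-1\ge5$ and $r=|x'|$. If $U=x_n+h(r)-st$ and
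$f=h'/\sqrt{1+h'^2}$, then
\begin{equation}\label{radial}
U_t-\tr(P(DU)D^2U)+c|DU|=|DU|\Big(c-f'-\frac Rrf-s\sqrt{1-f^2}\Big).
\end{equation}

\step{1. A fast finger.}
Choose $s>1$ and $\gamma'>\beta_N$ with $s\gamma'\le\gamma$. Let
$\varrho:[0,1]\to[0,r_N(\gamma')]$ be the inverse of the solution
of~\eqref{ode} for $\gamma'$. Since $r_N(\gamma')<R$, we can pick $\delta>0$
such that $\tilde\varrho(y)=\varrho(y)/s+\delta\arcsin y$ satisfies
$r_1:=\tilde\varrho(1)<R$. Let $f$ be the inverse of $\tilde\varrho$. As
$\tilde\varrho\ge\varrho/s$ and $\tilde\varrho'\ge\varrho'/s$, we have
\[
f'+\frac Rrf+s\sqrt{1-f^2}\le s\gamma'\le\gamma\quad\text{on }(0,r_1).
\]
The function $h(r)=\int_0^rf/\sqrt{1-f^2}$ is at least
$\delta\int_0^{f(r)}y(1-y^2)^{-1}dy$, so it tends to $+\infty$ at $r_1$.
By~\eqref{radial}, $x_n+h(|x'|)-st$ is a $C^2$ supersolution in
$\{|x'|<r_1\}$, provided that $c=\gamma$ there.

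\step{2. A slow front outside the tube.}
For $y=r/R>1$, let now $f=2y^2/(1+y^4)$, so that
$\sqrt{1-f^2}=(y^4-1)/(y^4+1)$. A computation gives
\[
f'+\frac Rrf+\sqrt{1-f^2}-1
=\frac{2(y-1)}{R(1+y^4)^2}\Big(R(1+y^4)-2(y+y^2+y^3+y^4)\Big).
\]
This is nonnegative, because $R\ge5$, $y+y^3\le1+y^4$ and $2y^2\le1+y^4$.
Let $k(r)=-\int_r^\infty f/\sqrt{1-f^2}$. Then $k\le0$, $k\to-\infty$ as
$r\downarrow R$, and $k^{(j)}=O(r^{-1-j})$ at infinity for $j=0,1,2$.
By~\eqref{radial}, $x_n+k(|x'|)-t$ is a subsolution in $\{|x'|>R\}$, provided
that $c=1$ there.

Fix $s'\in(1,s)$ and a smooth function $0\le\chi\le1$, equal to $1$ on $[0,1]$
and to $0$ on $[2,+\infty)$. Put $k_A(r)=\chi(r/A)k(r)$. For $|x'|\ge A$, the
first and second derivatives of $k_A(|x'|)$ are $O(A^{-2})$. So, for $A>R$
large enough, $x_n+k_A(|x'|)-s't$ is a subsolution in $\{|x'|>R\}$.

\step{3. Conclusion.}
On the cube $[-5A/2,5A/2]^N$, choose $c$ smooth with values in $[1,\gamma]$,
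equal to $\gamma$ for $|x'|\le r_1$ and to $1$ for $|x'|\ge R$. Extend $c$ and
$k_A$ periodically, and write $u_{e_n}=x_n+w(x',t)$. The two barriers are
$C^2$, are ordered with $w$ at $t=0$, and blow up in the right direction on
the lateral boundaries of their domains. The definition of viscosity solutions
therefore gives $w\le h-st$ and $w\ge k_A-s't$ in these domains. In
particular, if $\xi$ is a corner of the cube,
\[
w(0,t)\le-st,\qquad w(\xi,t)\ge-s't .
\]
Since $u^\e(x,t)=\arctan(x_n+\e w(x'/\e,t/\e))$, we get
\[
u^\e(0,1)\le-\arctan s<-\arctan s'\le u^\e((\e\xi,0),1).
\]
This excludes locally uniform convergence.
\end{proof}

Let $\gamma_n^*$ be the supremum of the numbers $\gamma$ such that
homogenization holds for every periodic Lipschitz continuous $c$ on $\R^n$
with $1\le c\le\gamma$. Theorems~\ref{thm:per} and~\ref{thm:sharp},
with~\eqref{beta}, give the following.

\begin{cor}
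We have $\gamma_n^*\ge\beta_n>\sqrt2$ for all $n\ge2$, and
$\gamma_n^*\le\beta_{n-1}$ for $n\ge7$. Hence
$\inf_n\gamma_n^*=\lim_n\gamma_n^*=\sqrt2$. For $n\ge7$, the corresponding
supremum over media independent of $x_n$ is exactly $\beta_{n-1}$.
\end{cor}

\begin{rem}\ \\
(i) Neither of the conditions~\eqref{LS} and $\gamma<\beta_n$ implies the
other. The first one allows a large contrast if $c$ varies slowly. The second
one allows any geometry and arbitrarily steep transitions; the constants in
Theorems~\ref{thm:flat} and~\ref{thm:lip} do not depend on $\Lambda$.\\
(ii) Our results are of interest for $n\ge3$, since $\gamma_2^*=+\infty$
by~\cite{cm14}. We do not determine $\gamma_n^*$ for a fixed $n\ge3$, nor the
laminar threshold for $3\le n\le6$. The restriction $n\ge7$ comes only from
Step 2 of the last proof.
\end{rem}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:ode}}

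Problem~\eqref{ode} is equivalent to
\begin{equation}\label{odeint}
f(r)=r^{1-N}\int_0^rs^{N-1}\big(\gamma-\sqrt{1-f(s)^2}\big)\,ds .
\end{equation}
The contraction principle gives a unique solution near $0$, which extends as
long as $|f|<1$. By~\eqref{odeint}, $(\gamma-1)r/N\le f(r)\le\gamma r/N$, and
$f$ is $C^1$ up to $0$ with $f'(0)=(\gamma-1)/N$. At a first zero of $f'$, we
would have $f''=(N-1)f/r^2>0$, which is impossible. So $f$ increases, and it
reaches $1$ at a point
\[
N/\gamma\le r_N(\gamma)\le N/(\gamma-1).
\]
There, $f'=\gamma-(N-1)/r_N(\gamma)>0$. These bounds also show that
$1<\beta_N<+\infty$.

Let $f_1,f_2$ correspond to $\gamma_1<\gamma_2$. Then $f_2>f_1$ for small
$r>0$. As long as $f_2\ge f_1$, \eqref{odeint} gives
$f_2-f_1\ge(\gamma_2-\gamma_1)r/N$. Hence $r_N(\gamma_2)<r_N(\gamma_1)$.

Suppose that $r_N(\gamma)\le N-1$ and let $\lambda\in(0,1)$. At the point
where $f=\lambda$, \eqref{odeint} gives
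$\lambda\le\frac{N-1}N(\gamma-\sqrt{1-\lambda^2})$. Optimizing in $\lambda$, we
find $\gamma^2\ge1+N^2/(N-1)^2$. This is the lower bound in~\eqref{beta}.

Finally, let $R=N-1\ge2$ and suppose that $r_N(\gamma)>R$. By~\eqref{ode} and
the Cauchy--Schwarz inequality, $f'\ge\gamma-\sqrt{1+R^2/r^2}$. Integrating
over $[R-\sqrt R,R]$, we get
\[
\gamma\le R^{-1/2}+\sqrt{1+(1-R^{-1/2})^{-2}} .
\]
So $\limsup\beta_N\le\sqrt2$.\qed

\subsection{Proof of Lemma~\ref{lem:ibp}}

For the mollifications $W_j$ of $W$, the two sides are equal, by integration
by parts. On the support of $\zeta$, we have $D^2W_j\ge-CI$ with $C$
independent of $j$, so $\mathcal M_\tau(DW_j,D^2W_j)$ is bounded from below.
Moreover $DW_j\to DW$ and $D^2W_j\to D^2W$ almost everywhere, because the
Alexandrov Hessian is the density of the absolutely continuous part of the
distributional Hessian~\cite[Chapter 6]{eg92}. We use Fatou's lemma on the
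left and dominated convergence on the right. For semiconcave functions, we
change $W$ into $-W$.\qed

\subsection{Proof of Lemma~\ref{lem:arrival}}

Let $u$ be the solution with initial datum $\dist(\cdot,S)$. The sets
$S+\B(0,\lambda)$ are admissible, so $u(\cdot,h)\le(u(\cdot,0)-h/2)^+$. By
comparison,
\[
u(\cdot,t+h)\le(u(\cdot,t)-h/2)^+,\qquad t,h\ge0 .
\]

(i) It follows that $m(y)\le m(x)+2u(y,m(x))$, so $m$ is upper semicontinuous.
It is lower semicontinuous since $\{m\le t\}=S_t$ is closed.

For $t>0$, the lower and upper half-relaxed limits of the solutions
$\min\{ju,1\}$, as $j\to\infty$, are the indicator functions of $\{m(x)>t\}$
and of $\{m(x)\ge t\}$. They are respectively a supersolution and a
subsolution of~\eqref{flow}. Suppose that $\varphi$ touches $m$ from below at
$x_0\notin S$. Then $\varphi(x)-t$ touches the first indicator function from
below at $(x_0,m(x_0))$, which gives the supersolution inequality. If
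$\varphi$ touches $m$ from above at $x_0\notin S$, we test the second one with
$1+\varphi(x)-t$. If $\varphi$ touches $m$ from above at $x_0\in S$, then
$\varphi$ has a local minimum at $x_0$, and the subsolution inequality is
obvious.

(ii) Let $U$ be an open neighborhood of $S_t\setminus\operatorname{int}S$ on
which $\tilde c=c$. The compact sets $\{u(\cdot,t)\le\delta\}$ decrease to
$S_t$ as $\delta\downarrow0$. So
$\{u(\cdot,t)\le\delta\}\setminus\operatorname{int}S\subset U$ for small
$\delta$. Since $u$ is nonincreasing in time and vanishes on $S$, the solution
$\min\{u,\delta\}$ is constant near each point of
$(\R^n\setminus U)\times(0,t)$. Hence it also solves the equation with
$\tilde c$ up to time $t$. We conclude by uniqueness.\qed

\subsection{Proof of Lemma~\ref{lem:window}}

Put $\mu=1/R$ and $\langle y\rangle=\sqrt{1+|y-x_0|^2}$. Let $u^1,u^2$ be two
bounded solutions of~\eqref{flow}, one of which satisfies the
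bound~\eqref{lsl}. We first estimate
\[
\Delta(s)=\sup_y\big\{u^1(y,s)-u^2(y,s)-\mu\langle y\rangle\big\}.
\]

\step{1. One time step.}
For $s_0\ge0$ and $T,\alpha>0$, consider, on $\R^{2n}\times[0,T]$,
\[
\Phi(x,y,s)=u^1(x,s_0+s)-u^2(y,s_0+s)-e^{4\Lambda s}|x-y|^4-\mu\langle y\rangle-\alpha s .
\]
Suppose that $\Phi$ attains its maximum at a point with $0<s<T$. (The endpoint
$T$ is avoided as usual, by subtracting $\delta/(T-s)$ and letting
$\delta\to0$.) Write
\[
E=e^{4\Lambda s},\qquad z=x-y,\qquad q_1=4E|z|^2z,\qquad q_2=q_1-\mu D\langle y\rangle .
\]
By~\cite[Theorem 8.3]{cil92}, there are matrices $X,Y$ with
$X\xi\cdot\xi-Y\xi'\cdot\xi'\le24E|z|^2|\xi-\xi'|^2$ for all $\xi,\xi'$, such that
\[
\alpha+4\Lambda E|z|^4\le\tr(P(q_1)X-P(q_2)Y)+n\mu+c(y)|q_2|-c(x)|q_1| .
\]
The last two terms add up to at most $4\Lambda E|z|^4+\gamma\mu$. The matrices
$P(q_i)$ are orthogonal projections, and
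$|P(q_1)-P(q_2)|\le C\min\{1,\mu/|q_1|\}$. So the trace is at most
\[
CE|z|^2|P(q_1)-P(q_2)|^2\le CE^{1/3}|q_1|^{2/3}\min\{1,\mu/|q_1|\}^2\le CE^{1/3}\mu^{2/3}.
\]
This is a contradiction if $\alpha=C'e^{2\Lambda T}\mu^{2/3}$ with $C'$ large.
For this choice, $\Phi$ is maximal at $s=0$, where $\Phi\le\Delta(s_0)+C$
by~\eqref{lsl}. Hence
\[
\Delta(s_0+s)\le\Delta(s_0)+C+\alpha T,\qquad0\le s\le T .
\]

\step{2. Iteration.}
We take $T=(\log R)/(6\Lambda)$. Then $\alpha T=C'R^{-1/3}T$ is bounded, and therefore
\begin{equation}\label{iter}
\Delta(t)\le\Delta(0)+C(1+t/\log R).
\end{equation}

\step{3. Truncation.}
For the sign $+$, let $\Theta(r)=\min\{(r-u_p(x_0,t))^+,t\}$, and take
$u^1=\Theta(u)$ and $u^2=\Theta(u_p)$. At time $0$, we have $u^1\le u^2$ in
$\B(x_0,Rt)$, and $u^1-u^2\le t\le\mu\langle y\rangle$ outside. So
$\Delta(0)\le0$, and~\eqref{iter} gives
\[
\min\{(u-u_p)^+(x_0,t),t\}\le1+C(1+t/\log R).
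\]
When $t$ and $R$ are large, the right-hand side is less than $t$, and the
result follows. For the sign $-$, we take
$\Theta(r)=-\min\{(u_p(x_0,t)-r)^+,t\}$, $u^1=\Theta(u_p)$ and
$u^2=\Theta(u)$.\qed

\end{document}
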